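\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sinfty}{\Sigma^{\infty}}
\newcommand{\Oinfty}{\Omega^{\infty}}
\newcommand{\sm}{\wedge}
\newcommand{\ra}{\rightarrow}
\newcommand{\xra}{\xrightarrow}
\newcommand{\one}{\langle 1\rangle}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Surj}{\operatorname{Surj}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\aug}{\operatorname{aug}}
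\newcommand{\Inf}{\operatorname{inf}}
\newcommand{\Cok}{\operatorname{Cok}J}

\begin{document}

\title[Deloopings of $QS^0$ and the units of the sphere]{Uniqueness of the cokernel of $J$, the deloopings of $QS^0$, and the units of the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By theorems of Bousfield and Kuhn, the space $\Oinfty X$ determines each telescopic localization of a spectrum $X$. We show that in some basic cases it determines $X$ itself. Let $S$ be the $p$--complete sphere spectrum, and let $J = L_{K(1)}S$.

The space $\Cok$ has exactly one infinite delooping, at every prime. The same is true of $QZ$, if $Z$ is a simply connected finite complex with trivial $K$--theory.

The infinite deloopings of the universal cover of $\Oinfty_0 S$ are classified by the elements $\lambda \in \pi_0J$, taken up to units. The delooping attached to $\lambda$ is the pullback of $S \ra J$ along $\lambda$, formed on $1$--connected covers.

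The spectrum of units $gl_1S$ corresponds to $\lambda = 0$ if $p$ is odd, and to the element of order two if $p=2$. In particular the additive and the multiplicative cokernel of $J$ are the same spectrum.

The method is to average a map of spaces over a large finite abelian $p$--group, using the Segal conjecture. This makes the map stable in a range, and does not change its effect on Morava $K$--theory at heights two and above.
\end{abstract}

\maketitle

\section{Introduction}

How much of a connective spectrum $X$ can be read off from the space $\Oinfty X$, once its infinite loop structure has been forgotten? Periodic homotopy theory gives a remarkable partial answer. Let $T(n)$ be the telescope of a $v_n$--self map of a finite complex of type $n$, with $n \geq 1$. Bousfield \cite{b87, b01} and Kuhn \cite{k89} constructed functors $\Phi_n$ from spaces to spectra with
$$ \Phi_n \Oinfty X \simeq L_{T(n)}X.$$
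Thus the space knows every periodic layer of the spectrum. These functors underlie Kuhn's analysis of the periodic homology of infinite loopspaces \cite{k06}, which is our starting point. They work one height at a time, and they do not tell us how the layers of $X$ are attached to each other.

The oldest test case for the global question is $QS^0$. Its components are all homotopy equivalent, and two of them are infinite loopspaces: $Q_0S^0$ under loop sum, and $Q_1S^0 = SG$ under smash product. The second structure defines the spectrum $sl_1S$, the connected cover of the spectrum of units $gl_1S$. It governs stable spherical fibrations, Thom spectra and their orientations. At a prime $p$, Sullivan split $SG$ as the product of a $K$--theoretic space, the image of $J$, and a complementary space $\Cok$. The same complement appears in $G/O \simeq BSO \times \Cok$.

The $K$--theoretic factors were understood as infinite loopspaces in the 1970's \cite{ap, mst, mqrt}. In particular, Adams and Priddy proved that $BSO$ has only one infinite delooping at each prime. The factor $\Cok$ carries all of the chromatic information above height one. It inherits one delooping $c$ from loop sum and another, $c_{\otimes}$, from smash product. The first is essentially the fiber of $S \ra L_{K(1)}S$. The telescopic functors show that $c$ and $c_{\otimes}$ have the same $T(n)$--localizations; this is the source of Rezk's logarithm \cite{rezk}. As far as we know, the spectrum $c_{\otimes}$ itself has not been identified.

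We prove the analogue of the Adams--Priddy theorem for the complementary factor: {\em $\Cok$ has only one infinite delooping.} So $c_{\otimes} \simeq c$. The same uniqueness holds for $QZ$, when $Z$ is a simply connected finite complex with trivial $K$--theory. For $QS^0$ itself uniqueness fails, and we measure the failure exactly. At an odd prime, the infinite deloopings of $Q_0S^0$ form a sequence
$$ S_1,\ S_p,\ S_{p^2},\ \dots,\ S_0,$$
which begins with the additive structure and ends with the multiplicative one. At the prime $2$ there is a similar list for the universal cover, and the multiplicative structure corresponds to the element of order two in $\pi_0L_{K(1)}S$.

To prove such results one must turn a map of spaces into a map of spectra without localizing. Let $F$ be a $p$--complete finite spectrum and $\Gamma$ a finite abelian $p$--group. By the Segal conjecture, the transfer $F \ra F^{B\Gamma}$ has a preferred retraction. Any based map $f: \Oinfty Y \ra \Oinfty F$ therefore has an {\em average}
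$$ \av_{\Gamma}(f): \Oinfty Y \xra{\tr} \Map(B\Gamma, \Oinfty Y) \xra{f} \Map(B\Gamma, \Oinfty F) \ra \Oinfty F.$$
We establish three things. \\

\noindent (1) For $n \geq 2$, the maps $\Phi_n(\av_{\Gamma}f)$ and $\Phi_n(f)$ agree in Morava $K$--theory. \\

\noindent (2) If $\Gamma = (\Z/p^m)^d$ with $m \gg d \gg 0$, then $\av_{\Gamma}(f)$ agrees with a map of spectra on homotopy groups in a large range. \\

\noindent (3) A self map of $\Cok$ that is a $v_n$--periodic equivalence for all $n$ is an equivalence. \\

Statement (1) holds because the Pontryagin ring $K(n)_*(B\Gamma)$ is local when $n \geq 2$. It is not local when $n=1$, and this is why $Q_0S^0$ has more than one delooping.

\section{Main results}

We fix a prime $p$. We let $S$ be the $p$--complete sphere spectrum, and a {\em $p$--complete finite spectrum} is the $p$--completion of a finite spectrum. The $d$--connected cover of a spectrum or based space $X$ is written $X\langle d \rangle$. A {\em delooping} of a space $Z$ is a connective spectrum $Y$ such that $\Oinfty Y$ is homotopy equivalent to $Z$ as a space. Deloopings are counted up to equivalence of spectra.

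\subsection{The cokernel of $J$} \label{J subsection}

For a spectrum $Y$, let $C(Y)$ be the $1$--connected cover of the fiber of $Y \ra L_{K(1)}Y$. Let $J = L_{K(1)}S$, let $e: S \ra J$ be the unit, and put
$$ c = C(S) = C(S\one), \qquad \Cok = \Oinfty c.$$

We recall some classical facts. The groups $\pi_kJ$ are finite for $k \geq 1$. By Sullivan's consequence of the Adams conjecture, the map $\Oinfty S\one \ra \Oinfty J\one$ has a section as a map of spaces \cite[Chapters V and VIII]{mqrt}. So
$$ c \ra S\one \xra{e} J\one$$
is a cofibration sequence which is split exact on homotopy groups. If $p$ is odd, then $\pi_0J = \Z_p$. If $p=2$, there is a cofibration sequence
$$ J \ra KO_2 \xra{\psi^3-1} KO_2 \xra{\partial} \Sigma J,$$
and $\pi_0J = \Z_2[\epsilon]/(2\epsilon, \epsilon^2)$, where $\epsilon = \partial(\eta)$.

\subsection{Uniqueness of deloopings}

\begin{thm} \label{unique thm} Let $F$ be either $S$ or a finite $p$--local spectrum with $K(1)_*(F) = 0$. Then every delooping of the space $\Oinfty C(F)$ is equivalent to $C(F)$.
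\end{thm}

In the first case, this says that $\Cok$ has a unique delooping. In the second case $C(F) = F\one$, and putting all the primes together gives the following.

\begin{cor} Let $Z$ be a simply connected finite complex with $\widetilde{KU}_*(Z) = 0$. If $Y$ is a connective spectrum with $\Oinfty Y \simeq QZ$ as spaces, then $Y \simeq \Sinfty Z$.
\end{cor}

\subsection{The deloopings of $QS^0$}

The space $\Oinfty S\one$ is the universal cover of $Q_0S^0$, completed at $p$. If $p$ is odd, it is just the completion of $Q_0S^0$.

\begin{defn} For $\lambda \in \pi_0J = [J,J]$, let $S_{\lambda}$ be the homotopy pullback
$$
\xymatrix{
S_{\lambda} \ar[r]^-{q_{\lambda}} \ar[d] & S\one \ar[d]^{e} \\
J\one \ar[r]^-{\lambda} & J\one.
}
$$
\end{defn}

For example, $S_1 = S\one$ and $S_0 = J\one \vee c$.

\begin{thm} \label{classification thm} Each $S_{\lambda}$ is a delooping of $\Oinfty S\one$, and every delooping of this space is equivalent to some $S_{\lambda}$. Furthermore, $S_{\lambda} \simeq S_{\lambda'}$ if and only if $\lambda' = u\lambda$ for a unit $u \in \pi_0J$.
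\end{thm}

So for odd $p$, a complete list without repetitions is given by $\lambda = p^i$ with $i \geq 0$, and $\lambda = 0$. For $p=2$ one must add $\lambda = 2^i + \epsilon$ with $i \geq 1$, and $\lambda = \epsilon$.

\subsection{The units of the sphere spectrum}

Subtracting $1$ shows that $(gl_1S)\one$ is a delooping of $\Oinfty S\one$. We find its place in the list.

\begin{thm} \label{units thm} There is a homotopy pullback square of spectra
$$
\xymatrix{
(gl_1S)\one \ar[r]^-{\log} \ar[d] & S\one \ar[d]^{e} \\
J\one \ar[r]^-{\lambda} & J\one,
}
$$
where $\lambda = 0$ if $p$ is odd, and $\lambda = \epsilon$ if $p=2$.
\end{thm}

The proof of Theorem \ref{classification thm} shows that $[(gl_1S)\one, S]$ is a free $\Z_p$--module of rank one, generated by $\log$. So this logarithm is unique up to a $p$--adic unit.

At an odd prime there are classical splittings of infinite loopspaces $G/O \simeq BSO \times \Cok$ and $BSTop \simeq BSO \times B\Cok$, in which $\Cok$ has its multiplicative structure \cite{mqrt, mst, may}. Theorem \ref{unique thm} identifies the second factors, and \cite{ap} identifies the first.

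\begin{cor} After completion at an odd prime, the spectra associated to $SG$, $G/O$ and $BSTop$ are
$$ sl_1S \simeq J\langle 0 \rangle \vee c, \qquad g/o \simeq bso \vee c, \qquad bstop \simeq bso \vee \Sigma c,$$
where $c$ is the fiber of the unit map from the sphere spectrum to the connective image of $J$ spectrum.
\end{cor}

\subsection{Averaging}

The results above rest on three theorems, which make precise the three statements of the introduction. The average $\av_{\Gamma}(f)$ is defined in \S \ref{average subsection}.

\begin{thm} \label{periodic thm} Let $Y$ be a spectrum, $F$ a $p$--complete finite spectrum, $f: \Oinfty Y \ra \Oinfty F$ a based map, and $\Gamma$ a finite abelian $p$--group. For all $n \geq 2$, the maps
$$ \Phi_n(\av_{\Gamma}f),\ \Phi_n(f): L_{T(n)}Y \ra L_{T(n)}F$$
induce the same map on $K(n)_*$. If the second is an equivalence, then so is the first.
\end{thm}

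\begin{thm} \label{deloop thm} Let $F$ be as in Theorem \ref{unique thm}, let $Y$ be a $1$--connected spectrum with finite homotopy groups, and let $f: \Oinfty Y \ra \Oinfty F$ be a based map. There is a map of spectra $a: Y \ra F$ with the following property. For each $N$ there is a nontrivial finite abelian $p$--group $\Gamma$ such that $a$ and $\av_{\Gamma}(f)$ agree on $\pi_k$ for all $k \leq N$.
\end{thm}

\begin{thm} \label{whitehead thm} Let $F$ be as in Theorem \ref{unique thm}, and let $\phi$ be a based self map of the space $\Oinfty C(F)$. If $\Phi_n(\phi)$ is an equivalence for all $n \geq 2$, then $\phi$ is an equivalence.
\end{thm}

\begin{rems} We compare these results with earlier work.

The closest uniqueness theorems known to us are those of Adams and Priddy \cite{ap} and Bousfield \cite{b87}, which concern $K$--theoretic spaces, and that of Kuhn \cite{k89}, which concerns a single localization. The existence of an infinite loop splitting of $SG$ at odd primes is due to May and Tornehave \cite{mqrt}. Our argument reproves it, but what is new is the identification of the second factor. At the prime $2$, Madsen's computations \cite{madsen} show that Sullivan's splitting of $G/O$ does not deloop. This fits with the nonvanishing of $\lambda$ in Theorem \ref{units thm}. At that prime we describe only the $1$--connected cover of $gl_1S$, and we do not determine how $\pi_1$ is attached to it.

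Rezk's logarithms \cite{rezk} have $K(n)$--local targets, and are given by an Euler factor in Hecke operators. The alternating sum in Proposition \ref{euler prop} is modelled on his formula. Carmeli \cite{carmeli} used the Segal conjecture to compute maps from $H\Z$ into $gl_1S$, while we use it to construct maps out of $gl_1S$. Theorem \ref{whitehead thm} is an analogue, for certain infinite loopspaces, of the Whitehead theorem of Barthel, Heuts and Meier for finite complexes \cite{bhm}.
\end{rems}

\subsection{Organization of the paper}

In \S \ref{average section} we define averages and prove Theorem \ref{periodic thm}. Theorem \ref{deloop thm} is proved in \S \ref{deloop section}, and Theorem \ref{whitehead thm} in \S \ref{whitehead section}. These are combined in \S \ref{proofs section} to prove Theorems \ref{unique thm}, \ref{classification thm} and \ref{units thm}. Appendix \ref{lee appendix} proves a known vanishing result used in \S \ref{whitehead section}.

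\section{Averages and telescopic functors} \label{average section}

We work in the $\infty$--categories of spaces and spectra. For a spectrum $X$ and a space $B$, we write $X^B$ for the function spectrum $F(B_+,X)$, and $\aug: X \sm B_+ \ra X$ for the map which collapses $B$ to a point. A group action always means an action in the Borel sense, that is, a local system on the classifying space of the group.

\subsection{Telescopic functors} \label{telescopic subsection}

We use the following properties of the functors $\Phi_n$, $n \geq 1$. They can be found in \cite{b01, k08}. \\

\noindent (1) $\Phi_n$ is a functor from based spaces to $T(n)$--local spectra, and there is a natural equivalence $\Phi_n\Oinfty \simeq L_{T(n)}$. \\

\noindent (2) $\Phi_n$ preserves fibration sequences, and inverts the maps $Z\langle d \rangle \ra Z$. It vanishes on $Z$ exactly when the $v_n$--periodic homotopy groups of $Z$ vanish. \\

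\noindent (3) If $V$ is a based finite complex of type $n$ which has a $v_n$--self map, there is a natural map $[V,Z] \ra [\Sinfty V, \Phi_nZ]$. When $Z = \Oinfty Y$, it is induced by the localization $Y \ra L_{T(n)}Y$. \\

We recall that $L_{T(1)} = L_{K(1)}$. The next lemma combines a theorem of Bousfield \cite[Cor.~4.8]{b01} with the acyclicity of Eilenberg--MacLane spaces \cite{rw}. For this form of it, see \cite[Prop.~2.11 and Rem.~2.12]{lmmt}.

\begin{lem} \label{acyclic lem} Let $n \geq 1$, and let $Z$ be an $n$--connected space whose homotopy groups are finite $p$--groups. If $\Phi_iZ \simeq *$ for $1 \leq i \leq n$, then $Z$ is $K(i)_*$--acyclic for $0 \leq i \leq n$.
\end{lem}

As a first consequence, the space $\Oinfty C(Y)$ depends only on the space $\Oinfty Y$. For $Y=S$, the acyclicity in the next lemma is the theorem of Hodgkin and Snaith \cite{hs}.

\begin{lem} \label{C lem} Suppose that the homotopy groups of $C(Y)$ are finite $p$--groups. Then $\Oinfty C(Y)$ is simply connected and $K(1)_*$--acyclic. Any based map from a simply connected $K(1)_*$--acyclic space to $\Oinfty Y$ lifts to $\Oinfty C(Y)$, uniquely up to homotopy.
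\end{lem}

\begin{proof} We have $\Phi_1\Oinfty C(Y) = L_{K(1)}C(Y) \simeq *$, so Lemma \ref{acyclic lem} gives the first statement. If $Z$ is $K(1)_*$--acyclic, then $\Map_*(Z, \Oinfty L_{K(1)}Y)$ is contractible. If $Z$ is simply connected, then based maps out of $Z$ lift uniquely to $1$--connected covers. The second statement follows.
\end{proof}

\subsection{The average of a map} \label{average subsection}

Let $\Gamma$ be a finite abelian $p$--group. The space $B\Gamma$ is an abelian group, and it acts by translation on $B(\Gamma/A)$ for each subgroup $A \leq \Gamma$. For any spectrum $X$ there are natural norm and inflation maps
$$ X \sm B(\Gamma/A)_+ \xra{N_{\Gamma/A}} X^{B(\Gamma/A)} \xra{\Inf} X^{B\Gamma}.$$
Both are $B\Gamma$--equivariant. For the norm, this is because it is the norm of the map $B^2A \ra B^2\Gamma$, whose fiber is $B(\Gamma/A)$, and so is a map of local systems on $B^2\Gamma$ \cite[\S I.1]{ns}. We write $\iota_A$ for the composite. The transfer $\tr_{\Gamma}: X \ra X^{B\Gamma}$ is the restriction of $N_{\Gamma}$ to the basepoint of $B\Gamma$.

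The Segal conjecture \cite{carlsson}, combined with the tom Dieck splitting, says that if $F$ is a $p$--complete finite spectrum, then
\begin{equation} \label{segal}
(\iota_A): \bigvee_{A \leq \Gamma} F \sm B(\Gamma/A)_+ \ra F^{B\Gamma}
\end{equation}
is an equivalence. Let
$$ \rho: F^{B\Gamma} \ra F \sm B\Gamma_+$$
be the projection onto the summand indexed by $A=0$. It is $B\Gamma$--equivariant, since (\ref{segal}) is, and $\aug \circ \rho \circ \tr_{\Gamma}$ is the identity of $F$.

\begin{defn} Given a based map $f: \Oinfty Y \ra \Oinfty F$, let $\av_{\Gamma}(f)$ be the composite
$$ \Oinfty Y \xra{\Oinfty \tr_{\Gamma}} \Oinfty(Y^{B\Gamma}) \xra{f^{B\Gamma}} \Oinfty(F^{B\Gamma}) \xra{\Oinfty(\aug \circ \rho)} \Oinfty F.$$
Here $f^{B\Gamma} = \Map(B\Gamma,f)$, which is a based $B\Gamma$--equivariant map of spaces.
\end{defn}

By naturality of the transfer, for any map of spectra $i: Y' \ra Y$ we have
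\begin{equation} \label{naturality}
\av_{\Gamma}(f \circ \Oinfty i) \simeq \av_{\Gamma}(f) \circ \Oinfty i.
\end{equation}

\subsection{Proof of Theorem \ref{periodic thm}} \label{periodic subsection}

Let $n \geq 1$ for now, and write $L$ for $L_{T(n)}$. By Kuhn's theorem on the vanishing of Tate spectra \cite{k04}, the norm $N_{\Gamma}: L(F \sm B\Gamma_+) \ra (LF)^{B\Gamma}$ is an equivalence. This gives an integration map
$$ \textstyle\int = \aug \circ N_{\Gamma}^{-1}: (LF)^{B\Gamma} \ra LF,$$
and $\int \circ \tr_{\Gamma}$ is the identity. We compare this retraction of the transfer with the one coming from the Segal conjecture. For a spectrum $X$, let $j: L(X^{B\Gamma}) \ra (LX)^{B\Gamma}$ be the canonical map.

\begin{lem} \label{local lem} If $n \geq 2$, the two maps $L(\aug \circ \rho)$ and $\int \circ j$ from $L(F^{B\Gamma})$ to $LF$ agree on $K(n)_*$.
\end{lem}

\begin{proof} Let $R$ be the Pontryagin ring $K(n)_*(B\Gamma)$, and let $\mathfrak m$ be its augmentation ideal. The dimension of $R$ over $K(n)_*$ is $|\Gamma|^n$, and $\mathfrak m$ is nilpotent \cite{rw}. To see the latter, it suffices to treat $\Gamma = \Z/p^m$. After setting $v_n=1$, the ring $R$ is dual to the Hopf algebra of functions on the $p^m$--torsion of the Honda formal group. On that group the Verschiebung is the $(n-1)$st power of the Frobenius, so it is nilpotent when $n \geq 2$. Dually, the $p$th power map is nilpotent on $\mathfrak m$.

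We check the lemma on each summand of (\ref{segal}). On the summand with $A=0$, both maps are $\aug$. On a summand with $A \neq 0$, the first map is null, and the second is $\aug \circ w$, where
$$ w = N_{\Gamma}^{-1} \circ \Inf \circ N_{\Gamma/A}: L(F \sm B(\Gamma/A)_+) \ra L(F \sm B\Gamma_+).$$
As $w$ is $B\Gamma$--equivariant, it induces a map of $R$--modules
$$ w_*: K(n)_*(F) \otimes K(n)_*(B(\Gamma/A)) \ra K(n)_*(F) \otimes R.$$
The source is annihilated by the kernel of $R \ra K(n)_*(B(\Gamma/A))$, and this kernel is nonzero by a count of dimensions. The target is a free $R$--module. An element of a free module which is annihilated by a nonzero ideal cannot have a unit among its coordinates. So the image of $w_*$ lies in $K(n)_*(F) \otimes \mathfrak m$, which is the kernel of $\aug_*$.
\end{proof}

For any based space $Z$ there is a canonical map $\Phi_n\Map(B\Gamma,Z) \ra (\Phi_nZ)^{B\Gamma}$. It is natural in $Z$, and it is $j$ when $Z = \Oinfty X$. So there is a commutative diagram
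\begin{equation} \label{coassembly}
\xymatrix@C=4em{
LY \ar[r]^-{L\tr_{\Gamma}} \ar[dr]_{\tr_{\Gamma}} & L(Y^{B\Gamma}) \ar[r]^{\Phi_n(f^{B\Gamma})} \ar[d]^j & L(F^{B\Gamma}) \ar[d]^j \\
& (LY)^{B\Gamma} \ar[r]^{(\Phi_nf)^{B\Gamma}} & (LF)^{B\Gamma}.
}
\end{equation}
Let $\theta$ be the composite along the top. Since $\Phi_nf$ is a map of spectra, it commutes with the transfer, and so
$$ \textstyle\int \circ j \circ \theta \simeq \int \circ \tr_{\Gamma} \circ \Phi_nf \simeq \Phi_nf.$$
On the other hand $\Phi_n(\av_{\Gamma}f) = L(\aug \circ \rho) \circ \theta$, by definition. The first statement of the theorem now follows from Lemma \ref{local lem}.

Suppose that $\Phi_nf$ is an equivalence. Then $\Phi_n(\av_{\Gamma}f) \circ (\Phi_nf)^{-1}$ is a self map of $LF$ which is the identity on $K(n)_*$. Its cofiber $X$ is $K(n)_*$--acyclic, and is dualizable in the $T(n)$--local category. Hence the endomorphism ring spectrum of $X$ is $T(n)$--local and $K(n)_*$--acyclic. By the Nilpotence Theorem such a ring spectrum is trivial \cite[Lemma 2.3]{lmmt}. So $X \simeq *$. \qed

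\section{Delooping an average} \label{deloop section}

A map between highly connected infinite loopspaces is automatically stable in a range. We use the action of a $d$--dimensional torus to shift the average up by $d$ dimensions, and so into the stable range.

Let $\TT = B(\Z^d)$ be the $d$--dimensional torus, and let $\Gamma = (\Z/p^m)^d$. The projection $\Z^d \ra \Gamma$ induces a homomorphism $\TT \ra B\Gamma$, so everything with a $B\Gamma$--action has a $\TT$--action.

\subsection{Two lemmas about torus actions}

\begin{lem} \label{D lem} There is a class $\sigma \in \pi_d^S(\TT_+)$ with the following properties. For a spectrum $X$ with a $\TT$--action, let $D: \Sigma^dX \ra X$ be multiplication by $\sigma$.

\noindent (1) There is a stable map $\omega: \TT_+ \ra S^d$ such that $\omega \circ D = \Sigma^d\aug$ when $X = \Sinfty \TT_+$.

\noindent (2) Every based $\TT$--equivariant map of spaces $\Oinfty X \ra \Oinfty X'$ commutes with $D_*: \pi_k \ra \pi_{k+d}$, for all $k \geq 2$.
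\end{lem}

\begin{proof} First let $d=1$. The ring spectrum $\Sinfty \TT_+$ is a wedge of two spheres, with basis $1 \in \pi_0$ and $s \in \pi_1$, where $\aug(s) = 0$. Since $\aug(s^2) = 0$, we have $s^2 = \alpha s$ for some $\alpha \in \pi_1^S = \Z/2$. Let $\sigma = s + \alpha$, so that $\sigma s = 0$. Define $\omega$ by $\omega(1) = 0$ and $\omega(s) = 1$. Then $\omega \circ D$ and $\aug$ agree on the basis, which proves (1).

For $k \geq 2$, the class $\sigma$ is represented by a map of spaces $S^{k+1} \ra \TT_+ \sm S^k \simeq S^{k+1} \vee S^k$, because $\eta$ is defined on $S^2$. Given $x: S^k \ra \Oinfty X$, the class $D_*x$ is the composite
$$ S^{k+1} \ra \TT_+ \sm S^k \xra{1 \sm x} \TT_+ \sm \Oinfty X \ra \Oinfty X.$$
This description uses only the based $\TT$--space $\Oinfty X$, which proves (2).

For general $d$, take the $d$--fold smash products of $\sigma$ and of $\omega$, changing the sign of the latter if necessary. Up to sign, $D$ is then the composite of the operators belonging to the $d$ circle factors.
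\end{proof}

Call a spectrum $W$ {\em $p$--finite} if the sum of its homotopy groups is a finite $p$--group.

\begin{lem} \label{kappa lem} Fix $d$ and a $p$--finite spectrum $W$, with trivial action. If $m$ is large, there is a $\TT$--equivariant map
$$ \kappa: W \sm B\Gamma_+ \ra W \sm \TT_+$$
with $\aug \circ \kappa \simeq \aug$.
\end{lem}

\begin{proof} Let $\mathcal C$ be the $\infty$--category of spectra with $\TT$--action equipped with an equivariant map to $W$. Regard $B\TT$ as the space of $\TT$--torsors, and let $P: B\TT \ra \mathcal C$ send a torsor $U$ to the object $\aug: W \sm U_+ \ra W$. The $\TT$--space $B\Gamma$ is the total space of the principal $\TT$--bundle classified by $p^m: B\TT \ra B\TT$. So the colimit of $P \circ p^m$ is $\aug: W \sm B\Gamma_+ \ra W$. The colimit of a constant diagram maps to its value. It therefore suffices to show that $P \circ p^m$ is constant when $m$ is large.

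The functor $P$ factors through $B\Aut_{\mathcal C}(W \sm \TT_+)$. Since $B\TT$ is simply connected, it lifts to the universal cover $B$ of this space. The space of endomorphisms of $W \sm \TT_+$ in $\mathcal C$ is a fiber of
$$ \Map(W, W \sm \TT_+) \ra \Map(W,W).$$
Since $W$ is $p$--finite, it follows that $B$ has finitely many nonzero homotopy groups, each of which is a finite $p$--group. The self map $p$ of $B\TT$ multiplies $H^{2i}(B\TT;\Z)$ by $p^i$. So a power of it kills the reduced cohomology of $B\TT$ with coefficients in any given finite abelian $p$--group. By climbing the Whitehead tower of $B$, we see that any map $B\TT \ra B$ becomes null after composition with a power of $p$.
\end{proof}

\subsection{Delooping in a range}

\begin{prop} \label{range prop} Let $Y$ be a $1$--connected spectrum, $F$ a $p$--complete finite spectrum, and $f: \Oinfty Y \ra \Oinfty F$ a based map. Let $u: F \ra W$ be a map to a $p$--finite spectrum. Then there is a nontrivial group $\Gamma = (\Z/p^m)^d$, and a map of spectra $a: Y \ra W$, such that $a_* = u_* \circ \av_{\Gamma}(f)_*$ on homotopy groups.
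\end{prop}

\begin{proof} Choose $d \geq 1$ such that $\pi_kW = 0$ for $k > d$. Then choose $m \geq 1$ and $\kappa$ as in Lemma \ref{kappa lem}. Let $\Theta$ be the composite
$$ \Oinfty(Y^{B\Gamma}) \xra{f^{B\Gamma}} \Oinfty(F^{B\Gamma}) \xra{\rho} \Oinfty(F \sm B\Gamma_+) \xra{\kappa \circ (u \sm 1)} \Oinfty(W \sm \TT_+).$$
This is a based $\TT$--equivariant map of spaces. Now consider the composite
$$ g: \Oinfty \Sigma^dY \xra{\Oinfty(D \circ \Sigma^d\tr_{\Gamma})} \Oinfty(Y^{B\Gamma}) \xra{\Theta} \Oinfty(W \sm \TT_+) \xra{\Oinfty(1 \sm \omega)} \Oinfty \Sigma^dW.$$

The spectrum $\Sigma^dY$ is $(d+1)$--connected. By the Freudenthal theorem, the fiber of the counit $\Sinfty\Oinfty\Sigma^dY \ra \Sigma^dY$ is at least $2d$--connected. Since $\Sigma^dW$ has no homotopy above dimension $2d$, the adjoint of $g$ factors through the counit. In other words, $g \simeq \Oinfty\Sigma^da$ for a map of spectra $a: Y \ra W$.

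Let $y \in \pi_kY$, where we may assume that $k \geq 2$. Using Lemma \ref{D lem}(2), Lemma \ref{D lem}(1) and Lemma \ref{kappa lem} in turn, we compute
\begin{equation*}
\begin{split}
a_*(y) & = \omega_*\Theta_*D_*(\tr_{\Gamma}y) \\
& = \omega_*D_*\Theta_*(\tr_{\Gamma}y) \\
& = \aug_*\Theta_*(\tr_{\Gamma}y) \\
& = u_*\av_{\Gamma}(f)_*(y). \qedhere
\end{split}
\end{equation*}
\end{proof}

\subsection{Proof of Theorem \ref{deloop thm}}

Let $P^N$ denote the $N$th Postnikov section, where $N \geq 2$. There is a $p$--finite spectrum $W$ and a map $P^NF \ra W$ which is an equivalence on $1$--connected covers. If $K(1)_*(F) = 0$, then $F$ is rationally trivial, and we take $W = P^NF$. If $F = S$, then the $k$--invariant $H\Z_p \ra \Sigma P^N(S\langle 0 \rangle)$ is killed by some power $p^r$. So $p^r: H\Z_p \ra H\Z_p$ lifts to $P^NS$, and we take $W$ to be the cofiber of a lift.

Let $\mathcal A_N$ be the set of classes in $[Y, P^N(F\one)]$ which agree with $\av_{\Gamma}(f)$ on $\pi_k$ for all $k \leq N$, for some nontrivial $\Gamma$. Since $Y$ is $1$--connected, the map $Y \ra W$ given by Proposition \ref{range prop} lifts to $W\one \simeq P^N(F\one)$. So $\mathcal A_N$ is not empty. It is finite, because $Y$ is bounded below and has finite homotopy groups.

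The sets $\mathcal A_N$ form an inverse system of nonempty finite sets, so their limit is nonempty. By the Milnor sequence, a point of the limit comes from a map $Y \ra F\one$. Its composite with $F\one \ra F$ is the map we want. \qed

\section{A Whitehead theorem for the cokernel of $J$} \label{whitehead section}

In this section $F$ is as in Theorem \ref{unique thm}, and $C = C(F)$. In both cases, the groups $\pi_kC$ are finite $p$--groups which inject into $\pi_kF$. Furthermore $L_{T(1)}C \simeq *$, and $C \ra F$ is a $T(n)_*$--isomorphism for $n \geq 2$.

Let $X = \Oinfty C$, and let $\phi: X \ra X$ be as in Theorem \ref{whitehead thm}. Since $\Phi_1X \simeq *$, the map $\Phi_n(\phi)$ is an equivalence for all $n \geq 1$. The proof has three steps. \\

\noindent{\bf Step 1} \ For large $k$, the group $\pi_kF$ is detected at heights at most $k-2$. \\

\noindent{\bf Step 2} \ For large $k$, the map $\phi$ is an isomorphism on $\pi_k$. \\

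\noindent{\bf Step 3} \ The map $\phi$ is an isomorphism on $\pi_k$ for all $k$.

\subsection{Step 1}

Let $L_n$ denote localization with respect to $K(0) \vee \dots \vee K(n)$. The proof of the next lemma is the argument of Hopkins and Ravenel for chromatic convergence \cite[\S 8.6]{ravenel}, with attention paid to degrees.

\begin{lem} \label{detect lem} For all large $k$, the map $\pi_kF \ra \pi_kL_{k-2}F$ is monic.
\end{lem}

\begin{proof} Let $F_0$ be the finite $p$--local spectrum whose completion is $F$. Let $C_n$ be the fiber of $S_{(p)} \ra L_nS_{(p)}$, and let $C_{-1} = S_{(p)}$. The functor $L_n$ is smashing and $F/F_0$ is rational, so the fiber of $F \ra L_nF$ is $C_n \sm F_0$. We must show that $\pi_k(C_{k-2} \sm F_0) \ra \pi_kF_0$ is zero for large $k$.

Each of the $BP$--module maps $BP \sm C_n \ra BP \sm C_{n-1}$ is zero on homotopy groups \cite[\S 8.6]{ravenel}. Let $DF_0$ be the dual of $F_0$, and let $r$ be the projective dimension of $BP_*(DF_0)$, which is finite \cite{cs}. The group $BP_*(C_n \sm F_0)$ is the group of $BP$--module maps from $BP \sm DF_0$ to $BP \sm C_n$. So the universal coefficient spectral sequence shows that
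$$ BP_*(C_{n+r+1} \sm F_0) \ra BP_*(C_n \sm F_0)$$
is zero. A map which is zero on $BP_*$ is zero on the $E_1$--term of the Adams--Novikov spectral sequence, and so raises filtration. It follows that every class in the image of $\pi_k(C_{k-2} \sm F_0) \ra \pi_kF_0$ has Adams--Novikov filtration at least $\lfloor (k-1)/(r+1) \rfloor$.

Now we use the vanishing curve of Hopkins and Smith, a consequence of the Nilpotence Theorem \cite{dhs}; see \cite{mathew} for a proof. It gives a function $h$, with $h(k)/k \ra 0$, such that every class in $\pi_kF_0$ of Adams--Novikov filtration greater than $h(k)$ is zero. The lemma follows.
\end{proof}

\begin{rem} When $F=S$ we have $r=0$, and the vanishing curve is not needed. Adams filtration is at least Adams--Novikov filtration, so the vanishing line of the classical Adams spectral sequence suffices.
\end{rem}

\subsection{Step 2}

Let $k$ be large, and suppose that $x \in \pi_kX$ has $\phi_*x = 0$. Let $X' = X\langle k-1 \rangle$, and let $\phi'$ be the self map of $X'$ induced by $\phi$. The fiber of $\phi'$ is $(k-2)$--connected, its homotopy groups are finite $p$--groups, and it is killed by every $\Phi_n$. By Lemma \ref{acyclic lem} it is $K(i)_*$--acyclic for $i \leq k-2$. So $L_{k-2}\Sinfty\phi'$ is an equivalence.

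It follows that the Hurewicz image of $x$ in $\pi_kL_{k-2}\Sinfty X'$ is zero. Applying the map $\Sinfty X' \ra \Sinfty\Oinfty C \ra C \ra F$, we see that $x$ maps to zero in $\pi_kL_{k-2}F$. By Lemma \ref{detect lem}, $x=0$. Thus $\phi_*$ is a monic endomorphism of the finite group $\pi_kX$, and so is an isomorphism.

\subsection{Step 3}

Let $K = K(\Z/p,2)$. The spectrum of maps from $\Sinfty K$ to $F$ is trivial, by Proposition \ref{lee prop}. So is the spectrum of maps from $\Sinfty K$ to $L_{K(1)}F$, because $K$ is $K(1)_*$--acyclic. Since $K$ is simply connected, we conclude that $\Map_*(K,X)$ is contractible. If $Q$ is the fiber of $\phi$, then $\Map_*(K,Q)$ is contractible as well.

By Step 2, $Q$ has only finitely many nonzero homotopy groups. Suppose that the top one is $\pi_qQ$, with $q \geq 2$. Then the $1$--connected cover of $\Omega^{q-2}Q$ is $K(\pi_qQ,2)$. Since $\pi_qQ$ is a nonzero finite $p$--group, there is a based map $K \ra \Omega^{q-2}Q$ which is nonzero on $\pi_2$. This contradicts the contractibility of $\Map_*(K,Q)$.

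So $\pi_kQ = 0$ for all $k \geq 2$, and $\phi$ is monic on $\pi_k$ for all $k \geq 2$. Since $X$ is simply connected with finite homotopy groups, $\phi$ is an equivalence. This proves Theorem \ref{whitehead thm}. \qed

\section{Proof of Theorems \ref{unique thm}, \ref{classification thm} and \ref{units thm}} \label{proofs section}

\subsection{Proof of Theorem \ref{unique thm}}

We keep the notation $C = C(F)$.

\begin{prop} \label{iso prop} Let $f: \Oinfty Y \ra \Oinfty F$ be the composite of a based equivalence $f_0: \Oinfty Y \ra \Oinfty C$ with the canonical map. Then, for every finite abelian $p$--group $\Gamma$, the average $\av_{\Gamma}(f)$ maps $\pi_*(\Oinfty Y)$ isomorphically onto $\pi_*C \subset \pi_*F$.
\end{prop}

\begin{proof} By Lemma \ref{C lem}, the space $\Oinfty Y \simeq \Oinfty C$ is simply connected and $K(1)_*$--acyclic, and so $\av_{\Gamma}(f)$ lifts to a map $g: \Oinfty Y \ra \Oinfty C$. Let $n \geq 2$. Since $C \ra F$ is a $T(n)_*$--isomorphism, $\Phi_n(f)$ is an equivalence. By Theorem \ref{periodic thm} so is $\Phi_n(\av_{\Gamma}f)$, and therefore so is $\Phi_n(g)$. Theorem \ref{whitehead thm}, applied to $g \circ f_0^{-1}$, shows that $g$ is an equivalence.
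\end{proof}

Now let $Y$ be a delooping of $\Oinfty C$, and choose $f$ as in the proposition. The spectrum $Y$ is $1$--connected with finite homotopy groups, so Theorem \ref{deloop thm} provides a map of spectra $a: Y \ra F$. By the proposition, $a$ maps $\pi_*Y$ isomorphically onto $\pi_*C$. Since $L_{K(1)}Y \simeq \Phi_1\Oinfty C \simeq *$, and $Y$ is $1$--connected, $a$ lifts to a map $Y \ra C$. This lift is an isomorphism on homotopy groups. \qed

\subsection{Proof of Theorem \ref{classification thm}} \label{classification subsection}

There is a cofibration sequence $c \ra S_{\lambda} \ra J\one$. Pulling back Sullivan's section gives a section of $\Oinfty S_{\lambda} \ra \Oinfty J\one$. Adding this section to the inclusion of the fiber gives an equivalence $\Cok \times \Oinfty J\one \simeq \Oinfty S_{\lambda}$. So every $S_{\lambda}$ has the same zeroth space as $S_1 = S\one$.

Conversely, let $Y$ be a delooping of $\Oinfty S\one$. Let $f: \Oinfty Y \ra \Oinfty S$ be the composite of a based equivalence $\Oinfty Y \simeq \Oinfty S\one$ with the canonical map. Then $\Phi_1f$ is an equivalence, and we define $e_Y$ to be the composite
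$$ e_Y: Y \ra L_{K(1)}Y \xra{\Phi_1f} J.$$
In particular, the homotopy groups of $C(Y)$ are finite $p$--groups. By Lemma \ref{C lem}, the spaces $\Oinfty C(Y)$ and $\Oinfty c$ have the same universal property, so $f$ is covered by an equivalence between them.

It follows that $f$ identifies $\pi_kC(Y) \ra \pi_kY$ with the split inclusion $\pi_kc \ra \pi_kS$, for all $k \geq 2$. The cokernel is therefore a finite group of the same order as $\pi_kJ$. It injects into $\pi_kJ$ under $e_Y$, by the definition of $C(Y)$. We conclude that
\begin{equation} \label{split}
0 \ra \pi_kC(Y) \ra \pi_kY \xra{e_Y} \pi_kJ \ra 0
\end{equation}
is split exact for all $k \geq 2$.

Let $a: Y \ra S$ be the map obtained from $f$ by Theorem \ref{deloop thm}. By (\ref{naturality}) and Proposition \ref{iso prop}, applied to $C(Y)$, every average of $f$ maps $\pi_*C(Y)$ isomorphically onto $\pi_*c$. Hence so does $a$. Since $e_Y$ is a $K(1)$--localization, there is a unique $\lambda \in [J,J]$ such that
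\begin{equation} \label{lambda}
e \circ a \simeq \lambda \circ e_Y.
\end{equation}
As $Y$ is $1$--connected, we obtain a homotopy commutative square
$$
\xymatrix{
Y \ar[r]^-{a} \ar[d]_{e_Y} & S\one \ar[d]^{e} \\
J\one \ar[r]^-{\lambda} & J\one.
}
$$
Both vertical maps are onto on homotopy groups, and $a$ induces an isomorphism between their kernels. So the square is a homotopy pullback, for any choice of homotopy, and $Y \simeq S_{\lambda}$.

It remains to decide when $S_{\lambda} \simeq S_{\lambda'}$. If $\lambda' = \lambda u$ for a unit $u$, then the self equivalence $u$ of the lower left corner $J\one$ induces an equivalence $S_{\lambda'} \simeq S_{\lambda}$.

For the converse, regard $q_{\lambda}$ as a map $S_{\lambda} \ra S$. It is a $K(n)_*$--isomorphism for all $n \geq 2$, since $J\one$ is $K(n)_*$--acyclic. By a theorem of Hovey \cite[\S 3]{hovey}, the $p$--complete sphere is local with respect to the wedge of any infinite set of Morava $K$--theories. Therefore $[S_{\lambda},S] \cong [S,S] = \Z_p$, with generator $q_{\lambda}$. If $g: S_{\lambda} \ra S_{\lambda'}$ is an equivalence, it follows that $q_{\lambda'} \circ g \simeq t\,q_{\lambda}$ for some $t \in \Z_p^{\times}$. The map $S_{\lambda} \ra J\one$ identifies $L_{K(1)}S_{\lambda}$ with $J$, and $L_{K(1)}q_{\lambda}$ with $\lambda$. So $\lambda' \cdot L_{K(1)}g = t\lambda$, and $L_{K(1)}g$ is a unit of $\pi_0J$. \qed

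\subsection{The average of $x \mapsto x-1$}

From now on, let $Y = (gl_1S)\one$, and let $f: \Oinfty Y \ra \Oinfty S$ be given by $f(x) = x-1$. For this map, Theorem \ref{periodic thm} can be sharpened to an exact formula, which also holds at height one.

Fix $n \geq 1$ and write $L = L_{T(n)}$. For a finite group $A$, let $|BA| \in \pi_0LS$ be the integral over $BA$ of the constant function $1$. Integration satisfies base change and Fubini's theorem \cite{csy}. It follows that $|B(A \times A')| = |BA|\,|BA'|$. It also follows that, for $A \leq \Gamma$, the composite
\begin{equation} \label{fubini}
LS \xra{\tr_{\Gamma/A}} (LS)^{B(\Gamma/A)} \xra{\Inf} (LS)^{B\Gamma} \xra{\int} LS
\end{equation}
is $|BA|$. Indeed, by base change, the first two maps send $1$ to the transfer of $1$ along $BA \ra B\Gamma$.

\begin{prop} \label{euler prop} Let $\Gamma$ be a finite abelian $p$--group of rank $d$, and let $b = |B\Z/p| \in \pi_0L_{T(n)}S$. Then
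$$ \Phi_n(\av_{\Gamma}f) \simeq \prod_{i=0}^{d-1}(1 - p^ib) \cdot \Phi_n(f).$$
\end{prop}

\begin{proof} For $A \leq \Gamma$, let $e_A$ be the projection of $S^{B\Gamma}$ onto those summands of (\ref{segal}) which are indexed by subgroups containing $A$. Let $\mu(A) = \mu(0,A)$ be the M\"obius function of the lattice of subgroups. By M\"obius inversion,
\begin{equation} \label{mobius}
\iota_0 \circ \rho = \sum_{A \leq \Gamma} \mu(A)\, e_A.
\end{equation}

The Segal conjecture identifies $S^{B\Gamma}$ with the $p$--completed fixed points of the genuine $\Gamma$--equivariant sphere. In these terms $e_A$ is the composite of passage to geometric $A$--fixed points and inflation from $\Gamma/A$. To see this, note that the summand indexed by $A'$ is inflated from the free $\Gamma/A'$--space $E(\Gamma/A')$. The composite is the identity on this summand if $A \leq A'$. Otherwise $E(\Gamma/A')$ has no $A$--fixed points, and the composite kills the summand.

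The space $\Oinfty Y$ is the $p$--primary factor of the universal cover of $SG$, with the infinite loop structure given by smash product. So the transfer $\tr_{\Gamma}$ for $Y$ sends a self equivalence $x$ of a sphere to its smash power $x^{\sm \Gamma}$, with $\Gamma$ permuting the factors. This is an equivariant self equivalence of a representation sphere, and its restriction to the $A$--fixed points is $x^{\sm \Gamma/A}$. Since $e_A(1) = 1$, we get a homotopy of based maps
$$ \Oinfty e_A \circ f^{B\Gamma} \circ \Oinfty\tr_{\Gamma} \simeq f^{B\Gamma} \circ \Oinfty(\Inf \circ \tr_{\Gamma/A}).$$

Apply $\Phi_n$, and let $\theta = \Phi_n(f^{B\Gamma}) \circ L\tr_{\Gamma}$ as in \S \ref{periodic subsection}. The square in (\ref{coassembly}) and the naturality of $\Inf \circ \tr_{\Gamma/A}$ give
$$ j \circ Le_A \circ \theta \simeq \Inf \circ \tr_{\Gamma/A} \circ \Phi_nf.$$
We have $L(\aug \circ \rho) = \int \circ j \circ L(\iota_0 \circ \rho)$, since $j \circ L\iota_0 = N_{\Gamma}$. So (\ref{mobius}) and (\ref{fubini}) yield
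$$ \Phi_n(\av_{\Gamma}f) = L(\aug \circ \rho) \circ \theta \simeq \sum_{A \leq \Gamma} \mu(A)\,|BA| \cdot \Phi_nf.$$

Finally, $\mu(A) = 0$ unless $A$ is elementary abelian. If $A$ is elementary abelian of rank $r$, then $\mu(A) = (-1)^rp^{r(r-1)/2}$ and $|BA| = b^r$. The number of such subgroups is the Gaussian binomial coefficient $\binom{d}{r}_p$, and the $q$--binomial theorem turns the sum into the stated product.
\end{proof}

\subsection{Proof of Theorem \ref{units thm}}

Take $n=1$ in Proposition \ref{euler prop}. If $p$ is odd, then $\pi_0J = \Z_p$ is detected in $p$--adic $K$--theory, where $|B\Z/p| = 1$. If $p=2$, then $|B\Z/2| = 1 + \epsilon$, by a theorem of Carmeli and Yuan \cite{cy}. Put $\lambda_0 = 1-b$, so that $\lambda_0 = 0$ for odd $p$, and $\lambda_0 = \epsilon$ for $p=2$. In both cases $p\lambda_0 = 0$. The proposition therefore says that
\begin{equation} \label{height one}
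\Phi_1(\av_{\Gamma}f) \simeq \lambda_0 \cdot \Phi_1f \quad \text{for all nontrivial } \Gamma.
\end{equation}

Let $\log = a$, $e_Y$ and $\lambda$ be as in \S \ref{classification subsection}. We have to show that $\lambda = \lambda_0$.

Fix $r \geq 1$. For all large $k$, the Moore space $V = S^k \cup_{p^r} D^{k+1}$ has a $v_1$--self map. Let $z \in \pi_kJ$ satisfy $p^rz = 0$. Since (\ref{split}) is split, $z = e_Y(y)$ for some $y \in \pi_kY$ with $p^ry = 0$. Extend $y$ to a map $V \ra \Oinfty Y$, apply property (3) of \S \ref{telescopic subsection} and (\ref{height one}), and restrict to the bottom cell. This shows that
$$ e_*\av_{\Gamma}(f)_*(y) = \lambda_0z \quad \text{for all nontrivial } \Gamma.$$
For a suitable $\Gamma$ we have $\av_{\Gamma}(f)_*(y) = a_*(y)$, and so by (\ref{lambda}) the left side is $\lambda z$. Thus $\delta = \lambda - \lambda_0$ annihilates the $p^r$--torsion of $\pi_kJ$ for all large $k$.

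For every $r$, the groups $\pi_kJ$ contain elements of order $p^r$ for arbitrarily large $k$. So $\delta$ is a torsion element of $\pi_0J$. If $p$ is odd, this means that $\delta = 0$.

If $p=2$, we must rule out $\delta = \epsilon$. The map $\psi^3-1$ is zero on $\pi_{8i+1}KO_2$ and on $\pi_{8i+2}KO_2$. So there is a class $z \in \pi_{8i+1}J$, of order dividing $4$, which maps to the generator $\bar z$ of $\pi_{8i+1}KO_2$. Since $\partial$ is a map of $J$--modules, $\epsilon z = \partial(\eta\bar z)$, which is nonzero. As $i$ can be arbitrarily large, $\delta \neq \epsilon$. So $\delta = 0$. \qed

\appendix

\section{The stable cohomotopy of $K(\Z/p,2)$} \label{lee appendix}

The following consequence of the Segal conjecture is due to C.-N.~Lee. We include a proof for completeness.

\begin{prop} \label{lee prop} If $F$ is a $p$--complete finite spectrum, then the spectrum of maps from $\Sinfty K(\Z/p,2)$ to $F$ is trivial.
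\end{prop}

\begin{proof} Let $V_{\bullet}$ be the nerve of $\Z/p$. This is a simplicial elementary abelian $p$--group with $V_q = (\Z/p)^q$, and $K(\Z/p,2)$ is the realization of $BV_{\bullet}$. Fix $k$, and define a contravariant functor on elementary abelian $p$--groups by $M(V) = \pi_k(F^{BV})$. By the spectral sequence of a cosimplicial spectrum, it suffices to show that the cochain complex $M(V_{\bullet})/M(0)$ is acyclic.

Let $M_r(V) \subset M(V)$ be the sum of the images of the groups $M(U)$, taken over all homomorphisms $V \ra U$ with $U$ of rank at most $r$. In terms of (\ref{segal}), this is the sum of the summands for which $V/A$ has rank at most $r$. In particular $M_0$ is the constant functor $M(0)$. If $U$ has rank $r \geq 1$, then (\ref{segal}) shows that pulling back gives a natural isomorphism
$$ \Z[\Surj(V,U)] \otimes_{\Z[\Aut U]} \bigl(M(U)/M_{r-1}(U)\bigr) \cong M_r(V)/M_{r-1}(V).$$
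Here $\Z[\Surj(V,U)]$ is regarded as a functor of $V$ by viewing it as the quotient of $\Z[\Hom(V,U)]$ by the span of the maps which are not onto. So it suffices to show that $\Z[\Surj(V_{\bullet},U)]$ is a contractible complex of $\Z[\Aut U]$--modules when $U \neq 0$.

The complex $\Z[\Hom(V_{\bullet},U)]$ is dual to the bar complex of the ring $\Z^U$ of functions on $U$, augmented by evaluation at $0$. Since $\Z$ is a projective $\Z^U$--module, its cohomology is a copy of $\Z$ in degree zero, carried by the zero homomorphism. Filtering by the rank of the image of a homomorphism, we get subquotients which are sums of the complexes $\Z[\Surj(V_{\bullet},U')]$ with $U' \leq U$. By induction on the rank, $\Z[\Surj(V_{\bullet},U)]$ is acyclic for $U \neq 0$.

This is a complex of finitely generated free $\Z[\Aut U]$--modules. Its $\Z$--dual is an acyclic chain complex of free $\Z[\Aut U]$--modules which is bounded below, and so is contractible. Dualizing again completes the proof.
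\end{proof}

\end{document}
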